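\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Curves of small genus on surfaces in $\PP^3$]{Explicit bounds for
curves of small genus on smooth surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

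\subjclass[2020]{14J70, 14J29, 14N10, 14J60}
\keywords{Rational and elliptic curves, lines and conics on surfaces,
Higgs bundles, Bogomolov inequality, foliations, webs}

\begin{abstract}
Let $S\subset\PP^3$ be an arbitrary smooth complex surface of degree
$d\ge16$. We prove that the rational and elliptic curves on $S$, of all
degrees and with arbitrary singularities, satisfy
\[
\sum_C\deg C\;\le\;\frac{10\,d\,(d-1)^2(d-2)}{d^2-18d+41}\;=\;10d^2+O(d).
\]
For large $d$ this is less than the bound of Clebsch and Salmon for the
number of lines alone, and the constant $10$ cannot be replaced by a number
smaller than $3$.

The same method shows that $S$ contains at most $10d(d-2)$ lines and at most
$5d^2+O(d)$ conics. It also gives an effective Lang--Vojta inequality: for
$d\ge20$, outside a curve of degree at most $54d(d-2)$, every irreducible
curve $C\subset S$ of geometric genus $g$ satisfies
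$2g-2>\frac19(d-19)\deg C$. The proofs use the Bogomolov inequality for a
Higgs bundle of rank six.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\PP^3$ be a smooth complex surface of degree $d$. For an
irreducible curve $C\subset S$ we denote by $g(C)$ its geometric genus. We
prove (Theorem~B) that, for $d\ge16$,
\begin{equation}\label{eq:intro}
\sum_{g(C)\le1}\deg C\;\le\;10d^2+O(d),
\end{equation}
with an explicit error term. The surface is not assumed to be general, and
nothing is assumed about the degrees or the singularities of the curves.

For lines the problem is classical. Clebsch and Salmon bounded their number
by $d(11d-24)$, Segre \cite{Se} by $(d-2)(11d-6)$, and Bauer and Rams
\cite{BR} by $11d^2-30d+18$. The Fermat surface contains $3d^2$ lines; see
\cite{BS} for other examples. These upper bounds all rest on the flecnodal
divisor. For curves of degree at most $e$, the generalized flecnodes of Guth
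and Zahl \cite{GZ} lead to bounds $c(e)d^2$ with an unspecified constant.
Already for conics, Falla Luza and Pereira \cite[Section~4]{FP} leave open
the computation that would give an explicit bound. Miyaoka \cite{Mi2}
bounded the number of rational curves of low degree on complete
intersections, but his method gives nothing for surfaces of large degree in
$\PP^3$.

For curves of unbounded degree, even the finiteness of the sum in
\eqref{eq:intro} is a case of Lang's conjecture. Bogomolov \cite{Bo1} proved
this finiteness on surfaces of general type with $c_1^2>c_2$, and Miyaoka
\cite{Mi1} made the result effective. No surface of degree $d\ge5$ in
$\PP^3$ satisfies this condition. Without it, the results of Lu and Miyaoka
\cite{LM} require restrictions on the singularities of the curves.
Finiteness on all surfaces of general type follows from a statement in the
recent preprint \cite[Corollary~18.3]{SMT}. We do not use that work, and we
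know of no explicit bound in terms of $d$ that has been obtained from it.
The point of \eqref{eq:intro} is its size: it is asymptotically within a
factor $10/3$ of the truth, and for $d\ge200$ our bound for \emph{all}
rational and elliptic curves is smaller than the bound of \cite{BR} for
lines.

\subsection{The setting}
We start from two known ideas. The first, due to Miyaoka \cite{Mi1}, is to
let the differentials of $S$ have poles of fractional order $\alpha$ along a
curve $C$, and then to optimize $\alpha$. The second, due to Simpson
\cite{Si}, is to regard the Miyaoka--Yau inequality as the Bogomolov
inequality for the Higgs bundle $\OO\oplus\Omega$, where $\Omega$ is the
cotangent bundle of $S$.

Let us see why these do not suffice. Suppose that $C$ is a union of elliptic
curves, and put $u=\alpha\deg C/d$. Up to a term which tends to zero with
$\alpha$, the resulting inequality is
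\[
\tfrac43(d-4)\,u-\tfrac13u^2\;\le\;\tfrac43(d-1)^2 .
\]
It holds for every $u$, and so says nothing about $\deg C$. We use instead
the Higgs bundle
\[
\OO\oplus\Omega\oplus\Sym^2\Omega ,
\]
and we allow a pole in a single direction, the \emph{square} of the conormal
of $C$. The expected inequality becomes
\[
\tfrac83(d-4)\,u-\tfrac16u^2\;\le\;\tfrac{20}3(d-1)^2 ,
\]
and this fails for a suitable $u$ as soon as $d\ge16$.

There are two difficulties. The curve has arbitrary singularities, and we
must show that they can only help. Moreover the new Higgs bundle need not be
semistable, because the components of $C$ may be leaves of a foliation or of
a $2$-web. We show that foliations never destabilize it, and that the
Bogomolov inequality survives when a web does. The last step uses the absence
of symmetric differentials on surfaces in $\PP^3$.

\subsection{The main theorem}
The genus enters only through the ratio of $2g(C)-2$ to $\deg C$.

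\begin{thmA}
Let $S\subset\PP^3$ be a smooth complex surface of degree $d\ge12$, and let
$\tau\ge-2$ be a rational number such that
\begin{equation}\label{eq:range}
2d-8-3\tau\;>\;\sqrt{5/2}\;(d-1).
\end{equation}
Then only finitely many irreducible curves $C\subset S$ satisfy
\begin{equation}\label{eq:tau}
2g(C)-2\;\le\;\tau\deg C ,
\end{equation}
and the sum of their degrees is at most
\[
\frac{30\,d\,(d-1)^2(d-2)}{2(2d-8-3\tau)^2-5(d-1)^2}\,.
\]
\end{thmA}

\subsection{Two applications}
The values $\tau=0$ and $\tau=-1$ give the following counts.

\begin{thmB}[A bound for rational and elliptic curves]
Let $S\subset\PP^3$ be a smooth complex surface of degree $d$. If $d\ge16$,
then
\[
\sum_{g(C)\le1}\deg C\;\le\;\frac{10\,d\,(d-1)^2(d-2)}{d^2-18d+41}\,.
\]
If $d\ge12$, the numbers $n_1$ of lines and $n_2$ of smooth conics on $S$
satisfy
\[
n_1+2n_2\;\le\;\frac{10\,d\,(d-1)^2(d-2)}{d^2-10d+15}\,.
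\]
\end{thmB}

The number $\tau$ may also grow linearly with $d$. On a \emph{very general}
surface of degree $d$, Clemens \cite{Cl} proved that
$2g(C)-2\ge(d-5)\deg C$ for every curve. We obtain about one ninth of this
on \emph{every} smooth surface, away from an exceptional curve.

\begin{thmC}[A bound for the genus]
Let $S\subset\PP^3$ be a smooth complex surface of degree $d\ge20$. There is
a reduced curve $\Xi\subset S$, possibly empty, of degree at most
$54\,d(d-2)$, such that
\[
2g(C)-2\;>\;\frac{d-19}{9}\,\deg C
\]
for every irreducible curve $C\subset S$ not contained in $\Xi$.
\end{thmC}

In Theorems~B and~C the orders of growth in $d$ are optimal
(Remarks~\ref{rem:sharpB} and~\ref{rem:sharpC}). We do not determine the
best constants, and we obtain no bound for all rational and elliptic curves
when $5\le d\le15$.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes the notation and states the known results
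that we use. Section~\ref{sec:modification} constructs the bundles of
differentials with fractional poles. Section~\ref{sec:higgs} introduces the
Higgs bundle and studies its destabilizing subsheaves. Theorem~A is proved
in Section~\ref{sec:main}, and Theorems~B and~C are deduced from it in
Sections~\ref{sec:B} and~\ref{sec:C}.

\section{Preliminaries}\label{sec:prelim}

From now on $S\subset\PP^3$ is a smooth surface of degree $d\ge12$, with
hyperplane class $H$. We put
\[
\kappa:=d-4,\qquad\text{so that}\qquad K_S=\kappa H .
\]

\subsection{Degrees and Chern characters}
Let $f\colon Y\to S$ be a surjective morphism from a smooth projective
surface; the case $Y=S$ is included. The pullback of $H$ is nef and big, and
is again denoted by $H$. For a real divisor class $\Lambda$ and a coherent
sheaf $F$ on $Y$ we set
\[
\delta(\Lambda):=\frac{\Lambda\cdot H}{H^2},\qquad
\|\Lambda\|^2:=\delta(\Lambda)^2-\frac{\Lambda^2}{H^2},\qquad
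q(F):=\frac{2\ch_2(F)}{H^2},
\]
and $\delta(F):=\delta(c_1(F))$. These numbers do not change when a class or
a vector bundle is pulled back from $S$. Both $\delta$ and $q$ are additive
in exact sequences. For a curve $C\subset S$ we have $\delta(C)=\deg C/d$.
The \emph{slope} of a nonzero torsion-free sheaf $F$ is $\delta(F)/\rk F$.

By the Hodge index theorem, $\|\cdot\|$ is a seminorm vanishing on $H$. We
call a divisor $X$ on $Y$ \emph{exceptional} if $f$ maps its support to a
finite set. Such a divisor is orthogonal to all pullbacks, so
\begin{equation}\label{eq:exc}
\delta(X)=0,\qquad X^2\le0,\qquad \|f^*\Lambda+X\|\ge\|\Lambda\| .
\end{equation}
A torsion-free sheaf $F$ has finite colength in the vector bundle $F^{**}$,
whence $q(F)\le q(F^{**})=q(F^*)$. In particular
\begin{equation}\label{eq:rankone}
q(F)\;\le\;\delta(F)^2-\|c_1(F)\|^2\qquad\text{if }\rk F=1 .
\end{equation}

\begin{lemma}\label{lem:torsion}
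Let $\mathcal G$ be a globally generated coherent sheaf on $Y$ whose support
is mapped by $f$ to a finite set. Then $q(\mathcal G)\ge0$.
\end{lemma}

\begin{proof}
Adding the generators one at a time, we filter $\mathcal G$ with quotients
$\OO_T$, where each $T$ is a closed subscheme with finite image in $S$. The
ideal of $T$ is $I_{T_0}(-X)$, with $X$ exceptional and $T_0$ of finite
length. By \eqref{eq:exc},
$\ch_2(\OO_T)=-\frac12X^2+\operatorname{length}T_0\ge0$.
\end{proof}

\subsection{The cotangent bundle}\label{subsec:cotangent}
Since $c_2(S)=d(d^2-4d+6)$, we have
\begin{equation}\label{eq:chern}
\begin{aligned}
\delta(\Omega)&=\kappa, & q(\Omega)&=4-d^2,\\
\delta(\Sym^2\Omega)&=3\kappa,\qquad & q(\Sym^2\Omega)&=\kappa^2+4(4-d^2).
\end{aligned}
\end{equation}
We shall use the following three theorems.
\begin{enumerate}
\item[(a)] Every nonzero subsheaf of $\Sym^k\Omega$ has slope at most
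$k\kappa/2$. Indeed $K_S$ is ample, so $S$ has a K\"ahler--Einstein metric
\cite{Ya}, and $\Sym^k\Omega$ is therefore semistable \cite{Ko}.
\item[(b)] An invertible subsheaf $L$ of the cotangent bundle of a smooth
projective surface is not big \cite{Bo2}. Thus, for $L\subset\Omega_Y$, the
inequality $\delta(L)>0$ implies $L^2\le0$.
\item[(c)] $H^0\bigl(S,\Sym^m\Omega\otimes\OO_S(j)\bigr)=0$ for $m\ge1$ and
$j<m$. This holds on every smooth subvariety of $\PP^N$ of dimension greater
than $N/2$ \cite{Sc}.
\end{enumerate}

\begin{lemma}\label{lem:A}
Let $A$ be a divisor on $S$ with a nonzero morphism
$\OO_S(A)\to\Sym^2\Omega$. Then $\delta(A)\le\kappa$ and
$\|A\|\ge\delta(A)+2$.
\end{lemma}

\begin{proof}
The first inequality is (a). If the second fails, then $A+2H$ has positive
degree and positive square, so it is big. Hence $m(A+2H)-H$ is linearly
equivalent to an effective divisor for some $m\ge1$. The $m$-th power of the
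given morphism then produces a nonzero section of
$\Sym^{2m}\Omega\otimes\OO_S(2m-1)$, contrary to (c).
\end{proof}

\subsection{Higgs sheaves}
A \emph{Higgs sheaf} on $Y$ is a torsion-free coherent sheaf $F$ with a
morphism $\theta\colon F\to F\otimes\Omega_Y$ such that
$\theta\wedge\theta=0$. Stability and semistability are tested on the slopes
of $\theta$-invariant subsheaves. If $F$ is not semistable, it has a unique
\emph{maximal destabilizing subsheaf}, the largest among the invariant
subsheaves of maximal slope. This subsheaf is saturated and semistable.

Simpson \cite[Theorem~1 and Proposition~3.4]{Si} proved that a Higgs bundle
$F$ which is stable with respect to an ample class satisfies
$2\ch_2(F)\le c_1(F)^2/\rk F$. We need a standard consequence for our class
$H$, which is only nef and big.

\begin{proposition}\label{prop:simpson}
If the Higgs sheaf $F$ is semistable with respect to $H$, then
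$q(F)\le\delta(F)^2/\rk F$.
\end{proposition}

\begin{proof}
A Jordan--H\"older filtration has stable quotients of the same slope as $F$,
so we may assume that $F$ is stable. Passing to $F^{**}$, we may assume that
it is locally free. Since intersection numbers with $H$ are integers, the
invariant subsheaves of smaller rank have slopes bounded away from the slope
of $F$. Their slopes with respect to a fixed ample class $H'$ are bounded
above. Hence $F$ is stable with respect to the ample class $H+\eta H'$ for
small rational $\eta>0$. Simpson's inequality and the Hodge index theorem
give the result.
\end{proof}

\section{The modification lemma}\label{sec:modification}

In this section $C\subset S$ is a reduced curve of degree $e$ whose
components $C_j$ all satisfy \eqref{eq:tau}, and $\alpha=m/n$ is a rational
number, with $0<m<n$.

Let $\nu_j\colon\tilde C_j\to S$ be the normalization of $C_j$. The
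\emph{conormal bundle} $\mathcal N_j$ is the kernel of
$\nu_j^*\Omega\to\Omega_{\tilde C_j}$. It is a line subbundle of
$\nu_j^*\Omega$, and
\begin{equation}\label{eq:conormal}
\deg\mathcal N_j\;\ge\;K_S\cdot C_j-(2g(C_j)-2)\;\ge\;(\kappa-\tau)\deg C_j .
\end{equation}

We first split $C$ into smooth curves by a base change. Take a general
pencil of planes. Its axis misses $C$, and none of its planes is tangent to
$S$ at a point of $C$. Blowing up the $d$ base points gives a fibration
$S^\sharp\to\PP^1$ which is smooth along $C$. Its relative canonical class
near $C$ is $K_S+2H=(d-2)H$. Let $B\to\PP^1$ be a connected Galois cover, of
degree $b$, which factors through every $\tilde C_j$, and let
\[
\rho\colon Z:=S^\sharp\times_{\PP^1}B\longrightarrow S .
\]
The surface $Z$ is integral, and it is smooth near $\rho^{-1}(C)$. We have
\[
\rho^*C=\Gamma_1+\dots+\Gamma_e ,
\]
where the $\Gamma_i$ are distinct sections of $Z\to B$, exactly $\deg C_j$
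of which lie over $C_j$. If $\Gamma_i$ lies over $C_j$, it maps to
$\tilde C_j$ with degree $b/\deg C_j$; let
$N_i\subset\rho^*\Omega|_{\Gamma_i}$ be the pullback of $\mathcal N_j$. The
normal bundle of a section is the relative tangent bundle, so
\begin{equation}\label{eq:sections}
\Gamma_i^2=-(d-2)\,b,\qquad \deg N_i\ge(\kappa-\tau)\,b .
\end{equation}

Next we extract roots. Choose local equations of the $\Gamma_i$ on a finite
open cover of $Z$, adjoin their $n$-th roots to $\CC(Z)$, and take the Galois
closure over $\CC(S)$, with group $G$. Let $Y$ be a $G$-equivariant
projective resolution of the normalization of $S^\sharp$ in this field. We
obtain morphisms $\pi\colon Y\to Z$ and $f=\rho\circ\pi$, and effective
divisors $D_i$ on $Y$ with
\[
\pi^*\Gamma_i=nD_i .
\]
As $m<n$, the morphism $\pi$ restricts to a morphism of schemes
$mD_i\to\Gamma_i$. For $k\in\{1,2\}$, let $Q_{i,k}$ be the pullback of
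$N_i^{-k}$ to $mD_i$. Dualizing the inclusion of $N_i^k$ gives a surjection
$(f^*\Sym^k\Omega)^*\to Q_{i,k}$.

\begin{definition}
Let $C'$ be a union of components of $C$, possibly empty. The
\emph{modification} $M_k(C')$ is the dual of the kernel of
\begin{equation}\label{eq:map}
(f^*\Sym^k\Omega)^*\longrightarrow
\bigoplus_{\rho(\Gamma_i)\subset C'}Q_{i,k}.
\end{equation}
\end{definition}

Thus $M_k(C')$ is a vector bundle on $Y$ which contains $f^*\Sym^k\Omega$
and has the same generic fibre. It is preserved by $G$, since $G$ permutes
the pairs $(\Gamma_i,N_i)$ lying over each component of $C$.

For a section $\omega$ of $f^*\Omega$ we write $\bar\omega$ for its image in
$\Omega_Y$. For a saturated subsheaf $F\subset\Sym^k\Omega$ we write $C'_F$
for the union of the components $C_j$ of $C'$ such that $\mathcal N_j^k$
lies in $F$ at the general point of $C_j$.

\begin{lemma}[Modification lemma]\label{lem:mod}
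Let $C'$ and $k$ be as above.
\begin{enumerate}
\item[(i)] One has
\[
q\bigl(M_k(C')\bigr)\;\ge\;q(\Sym^k\Omega)
+\alpha\,\delta(C')\,\bigl(2k(\kappa-\tau)-\alpha(d-2)\bigr).
\]
\item[(ii)] The maps $\omega\mapsto\bar\omega$ and
$\omega\omega'\mapsto\omega\otimes\bar\omega'+\omega'\otimes\bar\omega$
extend to morphisms
\[
M_1(C')\to\Omega_Y,\qquad M_2(C')\to f^*\Omega\otimes\Omega_Y .
\]
\item[(iii)] Let $F\subset\Sym^k\Omega$ be saturated, and let $\hat F$ be the
saturated subsheaf of $M_k(C')$ with the same generic fibre as $f^*F$. Then
\[
c_1(\hat F)=f^*\bigl(c_1(F)+\alpha C'_F\bigr)+X
\]
for some exceptional divisor $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal K$ and $\mathcal G$ be the kernel and the cokernel of
\eqref{eq:map}. Then
\[
q\bigl(M_k(C')\bigr)\;\ge\;q(\mathcal K)
\;=\;q(\Sym^k\Omega)-\sum_iq(Q_{i,k})+q(\mathcal G).
\]
The sheaf $\mathcal G$ is supported over the finitely many points of $Z$
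which lie on at least two of the $\Gamma_i$. Near such a point the $N_i$ are
trivial, so on a neighborhood of its preimage in $Y$ the sheaf $\mathcal G$
is a quotient of $\bigoplus\OO_{mD_i}$. Extending the resulting sections of
$\mathcal G$ by zero, we see that $\mathcal G$ is globally generated. By
Lemma~\ref{lem:torsion}, $q(\mathcal G)\ge0$.

By Riemann--Roch, $\ch_2(Q_{i,k})=\deg Q_{i,k}-\frac12(mD_i)^2$. Since
$mD_i=\alpha\,\pi^*\Gamma_i$, the projection formula and \eqref{eq:sections}
give
\begin{align*}
-2\ch_2(Q_{i,k})
&=\deg\pi\cdot\bigl(2k\alpha\deg N_i+\alpha^2\,\Gamma_i^2\bigr)\\
&\ge\deg f\cdot\alpha\bigl(2k(\kappa-\tau)-\alpha(d-2)\bigr).
\end{align*}
There are $\deg C'$ indices $i$, and $H^2=d\deg f$ on $Y$. This proves (i).

(ii) All the sheaves involved are locally free, so it is enough to work at
the generic point of a prime divisor $P\subset Y$. Near its image in $Z$,
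choose an equation $h_i$ of $\Gamma_i$ and a section $\omega_i$ of
$\rho^*\Omega$ which generates $N_i$ along $\Gamma_i$. Let $z_i$ be an
equation of $D_i$ in the discrete valuation ring $\OO_P$. By definition
$\mathcal K_P$ consists of the elements whose pairing with each
$z_i^{-m}\omega_i^k$ is regular. Dualizing,
\begin{equation}\label{eq:lattice}
M_k(C')_P=(f^*\Sym^k\Omega)_P+\sum_i\OO_P\cdot z_i^{-m}\omega_i^k ,
\end{equation}
the sum being over the $i$ with $\rho(\Gamma_i)\subset C'$ and
$P\subset D_i$.

The image of $\omega_i$ in $\Omega_Z$ restricts to the zero form on
$\Gamma_i$. It therefore lies in $\OO_Z\,dh_i+h_i\Omega_Z$. As $\pi^*h_i$ is
a unit times $z_i^n$, we get $\bar\omega_i\in z_i^{\,n-1}\Omega_Y$. Since
$m\le n-1$, both $z_i^{-m}\bar\omega_i$ and
$2\omega_i\otimes z_i^{-m}\bar\omega_i$ are regular.

(iii) It suffices to compare $\hat F$ with $f^*F$ at a prime divisor $P$
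which is not exceptional. There $f^*F$ is a direct summand of
$f^*\Sym^k\Omega$, and at most one index $i$ occurs in \eqref{eq:lattice}. If
none occurs, then $\hat F_P=(f^*F)_P$. If $\Gamma_i$ lies over a component
of $C'_F$, then $\omega_i^k$ is congruent modulo $z_i^n$ to a member $w$ of a
basis of $(f^*F)_P$. We may replace $\omega_i^k$ by $w$ in
\eqref{eq:lattice}, and
\[
\hat F_P=(f^*F)_P+\OO_P\cdot z_i^{-m}w .
\]
So the determinant acquires the divisor $mD_i=\alpha\,\pi^*\Gamma_i$ at $P$.
In the remaining case $\omega_i^k$ is a member of a basis of a complement of
$(f^*F)_P$, and again $\hat F_P=(f^*F)_P$.
\end{proof}

\section{The Higgs bundle}\label{sec:higgs}

\subsection{The constants and the definition}
Let $\tau$ be as in Theorem~A. We introduce the rational numbers
\begin{equation}\label{eq:constants}
\lambda:=\tfrac23\kappa-\tau,\qquad
u:=\frac{10(d-1)^2}{3\lambda},\qquad
\mu:=\frac{4\kappa+u}{6},\qquad
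\varepsilon:=2\lambda-\frac u6 .
\end{equation}

\begin{lemma}\label{lem:constants}
The following hold:
\begin{enumerate}
\item[(i)] $0<\varepsilon<d-2$ and $\varepsilon=2\kappa-2\tau-\mu$;
\item[(ii)] $\mu>\kappa$ and $3\mu(\mu-\kappa)\ge d^2-4$;
\item[(iii)] $2\kappa-\mu+2-\frac12\varepsilon\ge\frac1{10}(\mu-\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition \eqref{eq:range} reads $3\lambda>\sqrt{5/2}\,(d-1)$. It gives
$\varepsilon>0$ and $\lambda>\frac12(d-1)$. From
$\frac23(d-1)=\lambda+\tau+2$ we get
$u=5(d-1)\bigl(1+(\tau+2)/\lambda\bigr)$, and hence
\begin{equation}\label{eq:u}
5\kappa+15\;\le\;u\;\le\;5\kappa+35+10\tau .
\end{equation}
In particular $\varepsilon\le\frac43(d-1)-\frac56(d-1)<d-2$. The identity in
(i) follows from the definitions.

By \eqref{eq:u} we have $\mu\ge\frac12(3\kappa+5)$, so that
\[
3\mu(\mu-\kappa)\ge\tfrac34(3\kappa+5)(\kappa+5)\ge(\kappa+2)(\kappa+6)=d^2-4 .
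\]
Finally, ten times the difference of the two sides of (iii) equals
$7\kappa+20+10\tau-u$. By \eqref{eq:u} this is at least $2\kappa-15$, which
is positive because $d\ge12$.
\end{proof}

For the rest of this section, $C$ is a reduced curve whose components
satisfy \eqref{eq:tau}, and we suppose that
\begin{equation}\label{eq:large}
\deg C\;>\;d(d-2)\,u/\varepsilon .
\end{equation}
We put $\alpha:=du/\deg C$. Then
\begin{equation}\label{eq:alpha}
\alpha\,\delta(C)=u,\qquad \alpha(d-2)<\varepsilon .
\end{equation}
In particular $0<\alpha<1$, and Section~\ref{sec:modification} applies.

\begin{definition}
The \emph{Higgs bundle of $C$} is the rank six bundle
\[
E:=\OO_Y\oplus f^*\Omega\oplus M_2(C)
\]
on $Y$, with the field given by
\[
\theta(1)=0,\qquad\theta(\omega)=1\otimes\bar\omega,\qquad
\theta(\omega\omega')=\omega\otimes\bar\omega'+\omega'\otimes\bar\omega .
\]
\end{definition}

The field is regular by Lemma~\ref{lem:mod}(ii), and $\theta\wedge\theta=0$
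because $\bar\omega\wedge\bar\omega'+\bar\omega'\wedge\bar\omega=0$. By
\eqref{eq:chern} and Lemma~\ref{lem:mod}(iii) we have
$\delta(E)=4\kappa+u$. Thus $E$ has slope $\mu$.

\subsection{The destabilizing subsheaf}
Suppose that $E$ is not semistable, and let $W$ be its maximal destabilizing
subsheaf. Then $W\ne E$ and $\delta(W)>\mu\rk W$.

For $c\in\CC^*$, multiplication by $1,c,c^2$ on the three summands of $E$
conjugates $\theta$ to a scalar multiple of itself. It therefore preserves
$W$, and so $W$ is the direct sum of its intersections with the summands. By
uniqueness $W$ is also preserved by $G$, so its generic fibre is defined over
$\CC(S)$. Hence $W$ comes, as in Lemma~\ref{lem:mod}(iii), from saturated
subsheaves
\[
F_0\subset\OO_S,\qquad F_1\subset\Omega,\qquad F_2\subset\Sym^2\Omega .
\]
Invariance under $\theta$ means that contraction with vector fields maps
$F_k$ to $F_{k-1}$. In particular $F_0=\OO_S$. We write
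\[
C':=C_{F_2},\qquad u':=\alpha\,\delta(C')\le u .
\]
Applying Lemma~\ref{lem:mod}(iii) to $M_1(\emptyset)=f^*\Omega$ and to
$M_2(C)$, we find
\begin{equation}\label{eq:degW}
\delta(W)=\delta(F_1)+\delta(F_2)+u' .
\end{equation}

\begin{proposition}\label{prop:ranks}
One has $F_1=\Omega$ and $\rk F_2=2$.
\end{proposition}

\begin{proof}
If $F_2=0$, then $W$ has slope at most $\kappa/2<\mu$ by
\S\ref{subsec:cotangent}(a). If $\rk F_2\ge2$, the contractions of $F_2$
span $\Omega$ generically, so $F_1=\Omega$; in particular $\rk F_2=3$ would
give $W=E$. It remains to exclude $\rk F_2=1$. In that case $F_2$ is
invertible, and we distinguish two cases according to the discriminant of
the quadratic form which spans it.

\emph{(a) The discriminant is not zero.} Then $F_1=\Omega$ and $\rk W=4$.
The discriminant is a section of $2K_S-2c_1(F_2)$. It vanishes along $C'$,
where the form is a square. Hence $u'\le\delta(C')\le2\kappa-2\delta(F_2)$,
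and by \eqref{eq:degW}
\[
\delta(W)\le2\kappa+\tfrac12u'\le2\kappa+\tfrac12u=3\mu<4\mu ,
\]
a contradiction.

\emph{(b) The discriminant is zero.} Then $F_2=N^2$ for a saturated
invertible subsheaf $N\subset\Omega$. Thus $N$ is the conormal sheaf of a
foliation, and $C'=C_N$ is the union of the invariant components of $C$. Put
$y:=\kappa-\delta(N)$; by \S\ref{subsec:cotangent}(a), $y>0$. Either $F_1=N$
and $\rk W=3$, or $F_1=\Omega$ and $\rk W=4$. By \eqref{eq:degW} we have,
respectively,
\[
u'>3(\mu-\kappa)+3y\qquad\text{or}\qquad u'>3(\mu-\kappa)+\mu+2y .
\]
On the other hand $u'\le u=3(\mu-\kappa)+3\mu-\kappa$. In both cases we
conclude that
\begin{equation}\label{eq:y}
0<y<\mu,\qquad u'>3(\mu-\kappa)+y .
\end{equation}

We now consider the rank two bundle $M:=M_1(C')$ and its invertible subsheaf
$\hat N$. By Lemma~\ref{lem:mod}(iii),
\[
\delta(\hat N)=\kappa-y+u'>0,\qquad\delta(M/\hat N)=y .
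\]
By Lemma~\ref{lem:mod}(ii), $\hat N$ injects into $\Omega_Y$, so
$q(\hat N)\le0$ by \S\ref{subsec:cotangent}(b). With \eqref{eq:rankone} this
gives $q(M)\le y^2$. But Lemma~\ref{lem:mod}(i), \eqref{eq:alpha} and
Lemma~\ref{lem:constants}(i) give
\[
q(M)\ge4-d^2+u'(2\kappa-2\tau-\varepsilon)=4-d^2+\mu u' .
\]
By \eqref{eq:y} and Lemma~\ref{lem:constants}(ii), the right hand side is
greater than $\mu y>y^2$. This is a contradiction.
\end{proof}

\subsection{The Bogomolov inequality}
The one case left by Proposition~\ref{prop:ranks} corresponds to a $2$-web
on $S$. We do not exclude it, but we show that it does no harm.

\begin{proposition}\label{prop:bogomolov}
Whether or not $E$ is semistable, $q(E)\le6\mu^2$.
\end{proposition}

\begin{proof}
If $E$ is semistable, this is Proposition~\ref{prop:simpson}. Otherwise $W$
is semistable of rank five, and $R:=E/W$ is torsion-free of rank one. Write
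\[
\delta(W)=5\mu+t,\qquad\delta(R)=\mu-t,\qquad t>0 .
\]
By Proposition~\ref{prop:simpson} and \eqref{eq:rankone},
\begin{equation}\label{eq:defect}
\begin{aligned}
q(E)&\le\tfrac15(5\mu+t)^2+(\mu-t)^2-\|c_1(R)\|^2\\
&=6\mu^2+\tfrac65t^2-\|c_1(R)\|^2 .
\end{aligned}
\end{equation}
It is therefore enough to prove that $\|c_1(R)\|\ge\frac{11}{10}t$.

Put $A:=2K_S-c_1(\Sym^2\Omega/F_2)$. Dualizing the quotient map, and using
$(\Sym^2\Omega)^*\cong\Sym^2\Omega\otimes\OO_S(-2K_S)$, we obtain a nonzero
morphism $\OO_S(A)\to\Sym^2\Omega$. Let $C'':=C-C'$ and
$v:=\alpha\,\delta(C'')\ge0$. By Lemma~\ref{lem:mod}(iii),
\[
c_1(R)=f^*(2K_S-A+\alpha C'')+X
\]
with $X$ exceptional. Taking degrees,
\begin{equation}\label{eq:degA}
\delta(A)=t+2\kappa-\mu+v .
\end{equation}
Since $\delta(A)\le\kappa$ by Lemma~\ref{lem:A}, it follows that
$t\le\mu-\kappa$.

By adjunction, each component of $C$ satisfies
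\[
C_j^2\ge-2-\kappa\deg C_j\ge-(d-2)\deg C_j .
\]
Distinct components intersect nonnegatively, so
$(C'')^2\ge-(d-2)\deg C''$. By \eqref{eq:alpha},
\[
\|\alpha C''\|^2\le v^2+\alpha(d-2)\,v\le\bigl(v+\tfrac12\varepsilon\bigr)^2 .
\]
We now use in turn \eqref{eq:exc}, Lemma~\ref{lem:A}, \eqref{eq:degA} and
Lemma~\ref{lem:constants}(iii):
\begin{align*}
\|c_1(R)\|&\ge\|A\|-\|\alpha C''\|
\;\ge\;\delta(A)+2-v-\tfrac12\varepsilon\\
&=t+2\kappa-\mu+2-\tfrac12\varepsilon
\;\ge\;t+\tfrac1{10}(\mu-\kappa)\;\ge\;\tfrac{11}{10}\,t .
\end{align*}
As $(11/10)^2>6/5$, the proposition follows from \eqref{eq:defect}.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~A]
Since $3\lambda=2d-8-3\tau$, the bound in the statement equals
\[
\frac{30\,d\,(d-1)^2(d-2)}{18\lambda^2-5(d-1)^2}
\;=\;\frac{d(d-2)\,u}{\varepsilon}\,.
\]
If the theorem were false, finitely many distinct curves satisfying
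\eqref{eq:tau} would have a union $C$ satisfying \eqref{eq:large}. Let $E$ be
the Higgs bundle of $C$. By \eqref{eq:chern}, Lemma~\ref{lem:mod}(i) and
\eqref{eq:alpha},
\[
q(E)\;>\;\kappa^2+5(4-d^2)+u\,(4\kappa-4\tau-\varepsilon).
\]
We subtract $6\mu^2=\frac83\kappa^2+\frac43\kappa u+\frac16u^2$. Using
$\frac53\kappa^2+5(d^2-4)=\frac{20}3(d-1)^2$ and \eqref{eq:constants}, we
obtain
\begin{align*}
q(E)-6\mu^2
&>u\Bigl(4\lambda-\frac u6-\varepsilon\Bigr)-\frac{20}3(d-1)^2\\
&=2\lambda u-\frac{20}3(d-1)^2\;=\;0 .
\end{align*}
This contradicts Proposition~\ref{prop:bogomolov}.
\end{proof}

\section{A bound for rational and elliptic curves}\label{sec:B}

\begin{proof}[Proof of Theorem~B]
The curves with $g(C)\le1$ are those satisfying \eqref{eq:tau} with
$\tau=0$. For this value,
\[
2(2d-8)^2-5(d-1)^2=3(d^2-18d+41),
\]
which is positive for $d\ge16$. Thus \eqref{eq:range} holds, and Theorem~A
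gives the first inequality. Lines and smooth conics satisfy \eqref{eq:tau}
with $\tau=-1$, and
\[
2(2d-5)^2-5(d-1)^2=3(d^2-10d+15)
\]
is positive for $d\ge12$. This gives the second inequality.
\end{proof}

\begin{corollary}
A smooth surface of degree $d\ge12$ in $\PP^3$ contains at most
$10\,d(d-2)$ lines.
\end{corollary}

\begin{proof}
Take $\tau=-2$ in Theorem~A. The denominator is then $3(d-1)^2$.
\end{proof}

\begin{remark}\label{rem:sharpB}
The $3d^2$ lines of the Fermat surface show that the constant $10$ in
\eqref{eq:intro} cannot be lowered below $3$.

The bound $5d^2+O(d)$ for conics is also asymptotically within a factor
$10/3$ of the truth for even degrees $d=2r$. Let $Q$ be a general quadratic
form in $x,y,z,w$, and consider the surface
\[
x^d+y^d+z^d+Q^r=0 .
\]
It is a general member of the pencil spanned by $x^d+y^d+z^d$ and $Q^r$. By
Bertini's theorem it is smooth away from the base curve. It is smooth along
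the base curve as well, because $Q(0,0,0,1)\ne0$. It contains the $dr$ smooth
conics
\[
x=\zeta y,\quad Q=\eta z^2,\qquad\text{where }\zeta^d=\eta^r=-1 .
\]
Permuting $x,y,z$ cyclically, we obtain $\frac32d^2$ conics.
\end{remark}

\section{A bound for the genus}\label{sec:C}

\begin{proof}[Proof of Theorem~C]
Take $\tau=\frac19(d-19)$. Then $2d-8-3\tau=\frac53(d-1)$, so
\eqref{eq:range} holds, and the denominator in Theorem~A equals
$\frac59(d-1)^2$. The irreducible curves satisfying \eqref{eq:tau} are
therefore finite in number, and their union $\Xi$ has degree at most
$54\,d(d-2)$.
\end{proof}

\begin{remark}\label{rem:sharpC}
A general plane section of $S$ has $2g-2=(d-3)\deg C$, so the coefficient
$\frac19(d-19)$ cannot be replaced by one that grows faster than $d$. The
curve $\Xi$ contains every line of $S$, so on the Fermat surface its degree
is at least $3d^2$.
\end{remark}

\end{document}
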